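\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,enumerate}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\YM}{\mathcal{YM}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\UU}{\mathcal{U}}
\newcommand{\SP}{\mathcal{S}}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{remark}{Remark}[section]

\begin{document}

\title{Infinitely many non-minimal Yang-Mills connections for generic metrics on indefinite $4$-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $M$ be a closed oriented $4$-manifold with indefinite intersection form. We prove that a generic Riemannian metric on $M$ admits infinitely many irreducible, non-minimal $SU(2)$-Yang-Mills connections, with pairwise distinct energies. A corresponding statement holds for $SO(3)$. No symmetry or smallness is assumed. The proof uses the abelian solutions on high powers of a line bundle. Their Morse index obeys a Weyl law, whose leading coefficient can be changed by a deformation of the metric that keeps any finite number of critical values fixed. If there were only finitely many irreducible energy levels, the homology of the sublevel sets would forbid this change.
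\end{abstract}

\section{Introduction and statement of the main results}

In dimension four the Yang-Mills functional is conformally invariant and fails the Palais-Smale condition. Its self-dual and anti-self-dual critical points, the instantons, are well understood. Much less is known about the others. A min-max argument yields a solution only up to bubbling~\cite{Taubes88}, and what remains after bubbling may be flat, abelian, or an instanton. Gluing instantons to anti-instantons meets obstructions~\cite{Yin23,WY}. For non-minimal solutions on particular closed manifolds see \cite{SSU}, \cite{SS}, \cite{Bor}, \cite{Parker}, \cite{Wang}, \cite{Gritsch}; these constructions use a group of isometries or a special metric. For minimizers on $SO(3)$-bundles see \cite{Sedlacek}, \cite{Yin21}. Isobe and Marini~\cite{IM} raise the question of non-minimal and multiple solutions for the Dirichlet problem on the $4$-ball, and treat small boundary data by a finite dimensional reduction.

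We study the same question on a closed manifold, where there is no small parameter and no symmetry. It is the gauge-theoretic counterpart of Yau's problem on the existence of infinitely many minimal surfaces, which Irie, Marques and Neves~\cite{IMN} solved for generic metrics. We answer it for generic metrics on every indefinite $4$-manifold. We know of no earlier result of this kind on any closed $4$-manifold.

Some notation is needed for the statements. Let $M$ be a closed, connected, oriented smooth $4$-manifold, and let $b^{\pm}$ be the numbers of positive and negative eigenvalues of its intersection form. Let $\MM$ be the Baire space of smooth metrics on $M$, with the $C^\infty$ topology. An $SO(3)$-connection is a metric connection $A$ on an oriented Euclidean bundle $V$ of rank three. We identify $\mathfrak{so}(V)$ with $V$ by the cross product. Then
$$\YM_g(A):=\int_M|F_A|^2\,dv_g,\qquad \int_M\bigl(|F_A^+|^2-|F_A^-|^2\bigr)\,dv_g=4\pi^2p_1(V).$$
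The connection is \emph{Yang-Mills} if $d_A^*F_A=0$. It is an \emph{instanton} if $F_A^+=0$ or $F_A^-=0$, in which case its energy lies in $4\pi^2\Z$. We call it \emph{irreducible} if its holonomy group is the whole structure group. For $w\in H^2(M;\Z_2)$, let $\mathcal E(g,w)$ be the set of energies of the irreducible Yang-Mills connections, on bundles with $w_2=w$, which are not instantons.

\begin{theorem}\label{T1}
Assume $b^+\ge1$ and $b^-\ge 1$, and let $w$ be the reduction of an integral class. Then $\mathcal E(g,w)$ is infinite for all $g$ in a residual subset of $\MM$.
\end{theorem}

We call a Yang-Mills connection \emph{non-minimal} if it does not minimize the energy on its bundle.

\begin{theorem}\label{T2}
Assume $b^+\ge1$ and $b^-\ge1$.
\begin{enumerate}[(1)]
\item For all $g$ in a residual subset of $\MM$ there are infinitely many irreducible non-minimal $SU(2)$-Yang-Mills connections over $(M,g)$, with pairwise distinct energies.
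\item For every $N$, there are at least $N$ such connections for all $g$ in an open and dense subset of $\MM$.
\end{enumerate}
\end{theorem}

\begin{remark}
The theorems apply to the $4$-torus, to products of closed oriented surfaces and to the $K3$ surface. By the theorems of Donaldson and Freedman, they apply to every simply connected $M$ which is not homeomorphic, with either orientation, to $S^4$ or to a connected sum of copies of $\mathbb{CP}^2$.
\end{remark}

\begin{remark}
The proof does not prescribe $p_1$, and it does not cover definite manifolds or all metrics. Nor does it show that $\mathcal E(g,w)$ is unbounded. Unboundedness would follow from the discreteness of the set of critical values, a problem discussed in~\cite{WY}.
\end{remark}

The method is as follows. A line bundle $L$ gives abelian solutions on $\R\oplus L^n$, whose Morse index grows like $W(g)\,n^2$. The coefficient $W(g)$ is the integral of a discontinuous function of the curvature. For this reason its differential is singular along a hypersurface of $M$. The differential of a critical value, in contrast, is a smooth stress-energy tensor. Hence $W$ can be changed while finitely many critical values stay fixed. If $\mathcal E(g,w)$ were finite, we could thus change the index of the abelian solutions while every other critical level, including those due to bubbling, stays away from theirs. But in that situation the homology of the sublevel sets records the index, and this homology is stable under perturbations.

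Several ingredients come from elsewhere. The instability of abelian fields is due to Nielsen and Olesen~\cite{NO}; see \cite{AO} for the resulting non-abelian condensates and \cite{vB} for the spectrum on a flat torus. The spectral asymptotics are Demailly's~\cite{Demailly}. The idea of combining a Weyl law with Baire's theorem is taken from~\cite{IMN}, where the law concerns min-max values and not indices. The comparison of sublevel sets is the interleaving argument of persistent homology~\cite{CEH}.

In \S2 we compute $W$ and construct the deformations. In \S3 we study the critical values as functions of the metric. In \S4 we relate the index to the homology of the sublevel sets by a finite dimensional reduction. The theorems are proved in \S5.

\section{Asymptotic behavior of the index of abelian solutions}

From now on $b^{\pm}\geq1$, and $w$ is as in Theorem \ref{T1}.

\subsection{Abelian solutions and notation}

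For a symmetric $2$-tensor $h$, let $\dot\ast_h$ be the derivative in the direction $h$ of the Hodge star on $2$-forms. It exchanges $\Lambda^+$ and $\Lambda^-$. If $\hat h:\Lambda^+\to\Lambda^-$ is its restriction to $\Lambda^+$, then its restriction to $\Lambda^-$ is $-\hat h^t$. At each point, $h\mapsto\hat h$ is onto $\mathrm{Hom}(\Lambda^+,\Lambda^-)$. If $A(g)$ is a smooth family of $g$-Yang-Mills connections, the function $f(g)=\YM_g(A(g))$ therefore satisfies
\begin{equation}\label{var}
df_g(h)=-2\int_M\langle\hat hF^+,F^-\rangle\,dv_g .
\end{equation}
We call a smooth function $f$ on an open subset of $\MM$ \emph{regular} if for each $g$ there is a smooth tensor $S$ with $df_g(h)=\int_M\langle S,h\rangle\,dv_g$ for all $h$.

A Yang-Mills connection which is neither flat nor irreducible has holonomy algebra $\mathfrak{so}(2)$. It preserves a real line subbundle $\ell$. Its curvature is a harmonic $\ell$-valued $2$-form, whose class is $2\pi$ times the twisted Euler class of $\ell^\perp$ and so lies in a lattice in $H^2(M;\ell)$. There are finitely many $\ell$ up to isomorphism. Let $\Theta$ be the disjoint union of these lattices. For $\theta\in\Theta$ we write $\theta$ also for the harmonic representative, and set $e_\theta(g):=\|\theta\|^2_{L^2}$.

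For each $\ell$, this is a positive definite quadratic form on $H^2(M;\ell)$. We call its coefficients in a fixed basis the \emph{periods} of $g$. There are finitely many periods, they determine all the $e_\theta$, and they are regular by \eqref{var}. Locally uniformly in $g$, only finitely many $e_\theta(g)$ lie below a given bound.

Let $L$ be a Hermitian line bundle with $c_1(L)$ not torsion. Let $\omega=\omega_g$ be the harmonic representative of $2\pi c_1(L)$, and set $e(g):=\|\omega\|_{L^2}^2$. At each point there is an oriented orthonormal coframe in which
$$\omega=B_1e^{12}\pm B_2e^{34},\qquad B_1=\frac{|\omega^+|+|\omega^-|}{\sqrt2},\qquad B_2=\frac{\bigl||\omega^+|-|\omega^-|\bigr|}{\sqrt2}.$$
Set $V_n:=\R\oplus L^n$. Let $K_n(g)$ be the set of gauge classes of connections on $V_n$ which split as $\R\oplus L'$, where $L'$ has curvature $-in\omega$. These are Yang-Mills connections of energy $n^2e(g)$. Any two choices of $L'$ differ by a flat line bundle, so $K_n(g)$ is a finite union of tori of dimension $b_1=b_1(M)$.

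At such a connection $A$, write a $V_n$-valued $1$-form as $a^0+a^1$, with $a^0$ real and $a^1$ valued in $L'$. On the slice $d_A^*a=0$, half the Hessian of $\YM_g$ is
\begin{equation}\label{hess}
\|da^0\|^2+\langle H_Aa^1,a^1\rangle,\qquad H_A:=\nabla_A^*\nabla_A+\mathrm{Ric}+n\mathcal V.
\end{equation}
Here $\mathcal V$ is a Hermitian endomorphism of $T^*M\otimes\mathbb C$, linear in $\omega$, with eigenvalues $\pm2B_1,\pm2B_2$. This is the Weitzenb\"ock formula for $H_A$, which is the sum of the Jacobi operator and $d_Ad_A^*$. The operator $H_A$ preserves the coclosed and the exact forms in $\Omega^1(L')$, and it is positive on the latter.

Counting real multiplicities, we define
\begin{align*}
i_n^-(g)&:=\min_{A\in K_n(g)}\#\{\text{negative eigenvalues of }H_A\},\\
i_n^+(g)&:=\max_{A\in K_n(g)}\#\{\text{non-positive eigenvalues of }H_A\}.
\end{align*}
Since $K_n(g)$ is compact, $i_n^-$ is lower and $i_n^+$ is upper semicontinuous in $g$.

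\subsection{The Weyl law}

Let $\kappa(y)$ be the number of odd positive integers smaller than $y$. Let $\Sigma(g)\subset M$ be the set where $B_2=0$ or $B_1/B_2$ is an odd integer.

\begin{proposition}\label{Pweyl}
If $\Sigma(g)$ has measure zero, then
$$\lim_{n\to\infty}\frac{i_n^{\pm}(g)}{n^2}=W(g):=\frac1{2\pi^2}\int_MB_1B_2\,\kappa(B_1/B_2)\,dv_g.$$
\end{proposition}

\textit{Proof.} We use the following theorem of Demailly~\cite[\S2]{Demailly}. Give $L$ a connection of curvature $-i\omega$. Let $E$ be a Hermitian bundle with connection, and let $\mathcal V$ be a Hermitian endomorphism of $E$ with eigenvalues $v_j$. Let $N_n(\lambda)$ be the number of eigenvalues $\le\lambda$ of $n^{-1}\nabla^*\nabla+\mathcal V$ on $L^n\otimes E$, with complex multiplicities. Then, for $\lambda$ outside a countable set,
$$n^{-2}N_n(\lambda)\to\int_M\sum_j\nu(\lambda-v_j)\,dv_g.$$
Here $0\le\nu(s)\le Cs^2$, and at points where $B_2>0$,
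$$\nu(s)=\frac{B_1B_2}{4\pi^2}\,\#\{(p_1,p_2)\in\Z_{\ge0}^2:(2p_1+1)B_1+(2p_2+1)B_2<s\}.$$

In our case, off $\Sigma(g)$ and for $\lambda$ near $0$, only the eigenvalue $v_j=-2B_1$ contributes. It does so with $p_1=0$ and $(2p_2+1)B_2<B_1$. By dominated convergence, the limit above tends to $W(g)/2$ as $\lambda\to0$ from either side.

Every flat line bundle is obtained from one of finitely many, $\xi$, by adding to the connection a $1$-form in a fixed bounded set. Take $E=T^*M\otimes\xi$. Let $q_A$ and $q$ be the quadratic forms of $H_A$ and of $\nabla^*\nabla+n\mathcal V$ on $L^n\otimes E$. For every $\delta>0$, uniformly in $A$,
$$|q_A(a)-q(a)|\le\delta\|\nabla a\|^2+C_\delta\|a\|^2\le\delta q(a)+(C\delta n+C_\delta)\|a\|^2 .$$
So, for fixed $\lambda>0$ and large $n$, the real numbers of negative and of non-positive eigenvalues of $H_A$ lie between $2N_n(-\lambda)$ and $2N_n(\lambda)$. Now let $n\to\infty$ and then $\lambda\to0$. \hfill$\Box$

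\subsection{Deformations which fix the abelian curvature}

On the open set where $|\omega^+|>|\omega^-|>0$, we have $B_1>B_2>0$ and $\omega=B_1e^{12}+B_2e^{34}$. There we set
$$\tau:=\ast\omega,\qquad\mu:=\omega\wedge\omega=\tau\wedge\tau=2B_1B_2\,dv_g,\qquad u:=\frac{\tau\wedge\omega}{\mu}=\frac{B_1^2+B_2^2}{2B_1B_2}.$$
The ratios $B_1/B_2=1,3,5$ correspond to $u=1,\,5/3,\,13/5$. The planes $\Pi_1=\langle e^1,e^2\rangle$ and $\Pi_2=\langle e^3,e^4\rangle$ do not depend on the choice of coframe.

Let $D\subset M$ be an embedded open ball. We say that $(L,D)$ is \emph{admissible} for $g$ if $u$ takes the value $5/3$ in $D$ and, on $\overline D$,
$$|\omega^+|>|\omega^-|>0,\qquad 1<u<13/5,\qquad du\notin\Pi_1\cup\Pi_2 .$$
This is an open condition on $g$.

\begin{proposition}\label{Padm}
Every non-empty open subset of $\MM$ contains a metric for which some pair $(L,D)$ with $c_1(L)\equiv w\pmod 2$ is admissible.
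\end{proposition}

\begin{proposition}\label{Ppath}
Let $(L,D)$ be admissible for all metrics in an open set $U\subset\MM$, and let $\Phi:U\to\R^m$ have regular components. For every $g$ in a residual subset of $U$ there is a path $\gamma:[0,1]\to U$ with $\gamma(0)=g$ such that:
\begin{enumerate}[(1)]
\item $\Phi\circ\gamma$ is constant;
\item $\Sigma(\gamma(t))$ has measure zero for all $t$;
\item $W(\gamma(1))\ne W(\gamma(0))$.
\end{enumerate}
\end{proposition}

Both proofs use the following construction. It is valid for any harmonic form $\omega$ with $|\omega^+|>|\omega^-|>0$ on $\overline D$. Let $\DD_g$ be the space of symmetric tensors $h$, compactly supported in $D$, for which $\dot\ast_h\omega$ is closed. Call a vector field $X$ \emph{solenoidal} if it is compactly supported in $D$ and $d\,i_X\mu=0$.

\begin{lemma}\label{Ldef}
\begin{enumerate}[(1)]
\item For every solenoidal $X$ there is $h\in\DD_g$ with $\dot\ast_h\omega=\mathcal L_X\tau$ and $|h|\le C|\mathcal L_X\tau|$ pointwise.
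\item Given $h_1,\dots,h_s\in\DD_g$, there is a smooth family of metrics $g_y$, defined for small $y\in\R^s$, with $g_0=g$ and $\partial_{y_j}g_y|_{y=0}=h_j$. These metrics equal $g$ outside a compact subset of $D$, the form $\omega$ is harmonic for all of them, and $\partial_{y_j}g_y\in\DD_{g_y}$.
\item Every $h\in\DD_g$ extends to a family $h'\in\DD_{g'}$ depending continuously on $g'$ near $g$.
\end{enumerate}
\end{lemma}

\textit{Proof.} At a point of $\overline D$, the map $G\mapsto\ast_G\omega$ on inner products takes values in the $5$-dimensional quadric $\{\tau':\tau'\wedge\tau'=\omega\wedge\omega\}$. Its derivative at $g$ is $h\mapsto\hat h\omega^+-\hat h^t\omega^-$. As $\omega^\pm\ne0$, the kernel of this map in $\mathrm{Hom}(\Lambda^+,\Lambda^-)$ has dimension $4$. So the rank is $5$, and the map is a submersion onto the quadric. If $X$ is solenoidal, then $\mathcal L_X\tau$ is closed, and it is tangent to the quadric because $2\tau\wedge\mathcal L_X\tau=\mathcal L_X\mu=0$. This proves (1).

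Conversely, let $h\in\DD_g$. Since $H^2_c(D)=0$ and $\tau$ is non-degenerate, $\dot\ast_h\omega=d\,i_X\tau=\mathcal L_X\tau$ for some $X$ compactly supported in $D$. Tangency to the quadric shows that $X$ is solenoidal.

Let $R(G,\omega,\tau')$ be the point of the submanifold $\{G':\ast_{G'}\omega=\tau'\}$ nearest to $G$, with respect to a fixed background metric. It is smooth in its arguments near $(g,\omega,\tau)$, and it equals $G$ when $\ast_G\omega=\tau'$. Let $X_j$ correspond to $h_j$, and let $\phi_y$ be the time-one flow of $\sum y_jX_j$. Since $\phi_y$ preserves $\mu$, we may define
$$g_y:=R\Bigl(g+\sum y_jh_j,\ \omega,\ \phi_y^*\tau\Bigr)\ \text{ on }D,\qquad g_y:=g\ \text{ elsewhere}.$$
Then $\ast_{g_y}\omega=\phi_y^*\tau$ is closed, and $g_y=g+\sum y_jh_j+O(|y|^2)$. This gives (2).

For (3), let $\omega',\tau',\mu'$ be the forms belonging to $g'$. Define $X'$ by $i_{X'}\mu'=i_X\mu$, and let $\phi'_t$ be its flow. Take for $h'$ the derivative of $R(g'+th,\omega',\phi_t'^*\tau')$ at $t=0$. \hfill$\Box$

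\medskip
By part (2), a direction $h\in\DD_g$ changes $u$ at the rate $\dot u=(\dot\ast_h\omega\wedge\omega)/\mu$. We need some explicit directions. Let $v$ be a function on $D$ with $dv\neq0$, and let $Z$ be a compactly supported vector field with $dv(Z)=0$. Then $i_Z\mu=dv\wedge\zeta$ for a compactly supported $2$-form $\zeta$. For $\rho\in C^\infty(\R)$, the equation $i_X\mu=d(\rho(v)\zeta)$ defines a solenoidal field. It has the form $X=\rho'(v)Z+\rho(v)Z'$, with $Z'$ independent of $\rho$. Hence
\begin{equation}\label{osc}
\mathcal L_X\tau=\rho''(v)\,dv\wedge i_Z\tau+O\bigl(|\rho'(v)|+|\rho(v)|\bigr).
\end{equation}
For a covector $\xi$, a direct computation gives
$$\xi\wedge i_Z\tau\wedge\omega=\bigl(B_2^2(\xi_1Z_1+\xi_2Z_2)+B_1^2(\xi_3Z_3+\xi_4Z_4)\bigr)\,dv_g .$$
Since $B_1\ne B_2$, we conclude:
\begin{equation}\label{nondeg}
\xi\notin\Pi_1\cup\Pi_2\quad\Longrightarrow\quad \xi\wedge i_Z\tau\wedge\omega\ne0\ \text{ for some }Z\in\ker\xi .
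\end{equation}

\textit{Proof of Proposition \ref{Padm}.} Take $g$ in the given open set, and non-zero harmonic forms $\omega^+$ and $\omega^-$, self-dual and anti-self-dual respectively. By unique continuation there is a point $x_0$ where neither vanishes. Scale them so that $|\omega^+|=2|\omega^-|$ at $x_0$. Then $\omega=\omega^++\omega^-$ has $u(x_0)=5/3$.

In a small ball around $x_0$, choose $v$ with $v(x_0)=0$ and $\xi:=dv(x_0)\notin\Pi_1\cup\Pi_2$. Choose $Z$ with $Z(x_0)$ as in \eqref{nondeg}, and $\rho(s)=s^3/6$. Lemma \ref{Ldef} gives a family $g_t$. Since $X$ vanishes to second order at $x_0$, the values of $g_t$, $\tau$ and $u$ at $x_0$ do not depend on $t$. By \eqref{osc},
$$du_t(x_0)=du(x_0)+tc\,\xi+O(t^2),\qquad c\ne0.$$
For small $t\neq0$ this covector has non-zero components in both planes. The conditions of admissibility then hold for $g_t$ and $\omega$ on a small ball $D$.

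These conditions are open in the real class $[\omega]$ and invariant under its scaling. The rays through integral classes congruent to $w$ are dense in $H^2(M;\R)$, so we may replace $[\omega]$ by $2\pi c_1(L)$ for a suitable $L$. \hfill$\Box$

\medskip
\textit{Proof of Proposition \ref{Ppath}.} We first choose the residual set. The set $\Sigma(g)$ is a countable union of zero sets of functions $a|\omega^+|^2-b|\omega^-|^2$, with fixed constants $(a,b)\ne(0,0)$. None of these functions vanishes identically, because $du\ne0$ on $D$. If $g$ is real analytic, so are these functions, and their zero sets are null. Analytic metrics are dense, and the measure of each zero set is upper semicontinuous in $g$. So $\Sigma(g)$ is null on a residual subset of $U$.

By Lemma \ref{Ldef}(3), the rank $r(g)$ of $d\Phi_g|_{\DD_g}$ is lower semicontinuous. Being bounded, it is locally constant on an open dense set. We fix $g$ in both sets, and write $r=r(g)$.

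Along a family $g_y$ as in Lemma \ref{Ldef}(2), nothing changes outside $D$. Inside $D$, the form $\mu$ is fixed, and $\Sigma(g_y)\cap D$ is the smooth hypersurface $\{u_y=5/3\}$. Thus $\Sigma(g_y)$ is null, and
$$W(g_y)=\mathrm{const}+\frac1{4\pi^2}\int_{D\cap\{u_y>5/3\}}\mu .$$
This is a smooth function of $y$. Its derivative at $y=0$ in the direction $h$ is
$$\dot W(h)=\int_\Gamma\frac{\dot\ast_h\omega\wedge\omega}{\mu}\,d\sigma,\qquad\Gamma:=D\cap\{u=5/3\},$$
for a smooth positive measure $\sigma$ on $\Gamma$ which does not depend on $h$.

We claim that some $h\in\DD_g$ has $d\Phi_g(h)=0$ and $\dot W(h)\ne0$. Otherwise $\dot W$ is a linear combination of the components of $d\Phi_g$ on $\DD_g$. As these are regular,
\begin{equation}\label{L1}
|\dot W(h)|\le C\|h\|_{L^1}\qquad\text{for all }h\in\DD_g .
\end{equation}
Take $v=u-5/3$. By \eqref{nondeg} and admissibility, we can choose $Z$, tangent to the level sets of $v$ and supported near a point of $\Gamma$, so that $(dv\wedge i_Z\tau\wedge\omega)/\mu$ is non-negative and does not vanish identically on $\Gamma$. Take $\rho(s)=\epsilon^2\rho_0(s/\epsilon)$, where $\rho_0$ has compact support, $\rho_0(0)=\rho_0'(0)=0$ and $\rho_0''(0)=1$.

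Let $h_\epsilon$ be given by Lemma \ref{Ldef}(1). By \eqref{osc}, the $h_\epsilon$ are uniformly bounded and supported in $\{|v|\le C\epsilon\}$, so $\|h_\epsilon\|_{L^1}\to0$. On $\Gamma$, however, $\dot\ast_{h_\epsilon}\omega=dv\wedge i_Z\tau$. Hence $\dot W(h_\epsilon)$ is a positive constant. This contradicts \eqref{L1} and proves the claim.

Finally, choose $h_1,\dots,h_r\in\DD_g$ with independent images under $d\Phi_g$, and let $h_{r+1}=h$ be given by the claim. Form the family $g_y$, $y\in\R^{r+1}$. Near $0$, the map $y\mapsto\Phi(g_y)$ has rank at least $r$. Its rank is at most $r(g_y)=r$, since $\partial_{y_j}g_y\in\DD_{g_y}$. By the constant rank theorem, its level set through $0$ is a curve tangent to the last axis. A short arc of this curve gives $\gamma$. \hfill$\Box$

\section{The critical values as functions of the metric}

\subsection{Branches of solutions}

Yang-Mills connections may be degenerate. The next proposition lets us follow their energies without any transversality theorem. We write $L^2_k$ for the usual Sobolev spaces.

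\begin{proposition}\label{Pbranch}
There are a residual set $\mathcal R\subset\MM$, countably many open sets $O_\alpha\subset\MM$, and smooth families $A_\alpha(g)$, $g\in O_\alpha$, of $g$-Yang-Mills connections of class $L^2_4$, with the following properties.
\begin{enumerate}[(1)]
\item The functions $f_\alpha(g):=\YM_g(A_\alpha(g))$ are regular.
\item If $g\in\mathcal R$ and $A$ is $g$-Yang-Mills, there is $\alpha$ with $g\in O_\alpha$ and $f_\alpha(g)=\YM_g(A)$. We may take $A_\alpha(g)$ arbitrarily $L^2_4$-close to a gauge transform of $A$.
\end{enumerate}
Moreover, on any closed Riemannian $4$-manifold the set of energies of Yang-Mills connections is countable.
\end{proposition}

Let $\MM^5$ be the separable Banach manifold of $C^5$ metrics. The proof rests on the following lemma, which uses a device familiar from the study of nodal sets (cf.~\cite{Bar}).

\begin{lemma}\label{Lzero}
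Let $G_1,G_2,\dots$ be smooth functions on an open subset of $\MM^5\times\R^m$, real analytic in the variable $x\in\R^m$. There are countably many smooth maps $x_j$, from open subsets of $\MM^5$ to $\R^m$, with this property. If $(g,x)$ is a common zero of the $G_i$, then $x$ is joined to some $x_j(g)$ by a smooth path of common zeros of the $G_i(g,\cdot)$, and the path may be taken of arbitrarily small diameter.
\end{lemma}

\textit{Proof.} We argue by induction on $m$, the case $m=0$ being trivial. If all the $G_i(g,\cdot)$ vanish on a ball around $x$, the constant maps with rational values suffice.

Otherwise, by analyticity, some $G_i(g,\cdot)$ vanishes at $x$ to finite order. Then some partial derivative $G$ of $G_i$ in the $x$ variables, possibly $G_i$ itself, satisfies $G=0$ and $\partial_xG\ne0$ at $(g,x)$. There are countably many such $G$. For each of them, the set $\{G=0,\ \partial_xG\ne0\}$ is a countable union of graphs over open subsets of $\MM^5\times\R^{m-1}$. These graphs are smooth, and analytic in the second variable. Apply the induction hypothesis to the restrictions of the $G_i$ to each graph. \hfill$\Box$

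\medskip
\textit{Proof of Proposition \ref{Pbranch}.} Let $A_0$ be a smooth Yang-Mills connection for a smooth metric $g_0$. Consider the map
$$(g,a)\mapsto\bigl(d^{*_g}_{A_0+a}F_{A_0+a},\ d_{A_0}^{*_{g_0}}a\bigr),\qquad \MM^5\times L^2_4\to L^2_2\times L^2_3 .$$
It is smooth, and polynomial in $a$. Its derivative in $a$ at $(g_0,0)$ is overdetermined elliptic, so it has a finite dimensional kernel $\R^m$ and a closed range. We solve the component of the equation in this range by the implicit function theorem. The result is a map $a(g,x)$, $x\in\R^m$, which is smooth and is analytic in $x$. The remaining component, paired with a basis of the cokernel, gives functions $G_i(g,x)$ as in Lemma \ref{Lzero}.

By the Coulomb gauge theorem, every solution $(g,A)$ near $(g_0,A_0)$ is gauge equivalent to $A_0+a(g,x)$ for a common zero $(g,x)$ of the $G_i$. There are countably many bundles, and on each the space of pairs $(g,A)$ is second countable. Hence countably many of these local models cover all solutions.

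Lemma \ref{Lzero} now gives countably many smooth families $A_\alpha(g)=A_0+a(g,x_j(g))$. The energy is constant along a smooth path of solutions for a fixed metric. So, for \emph{every} $g$, each solution has the energy of some nearby $A_\alpha(g)$ which is itself a solution. This proves the last assertion; the argument did not use the hypothesis on $b^\pm$.

Let $C_\alpha\subset\MM$ be the set of $g$ for which $A_\alpha(g)$ is defined and Yang-Mills. It is closed in the domain of $A_\alpha$. Let $O_\alpha$ be its interior, and let $\mathcal R$ be the complement of the union of the nowhere dense sets $C_\alpha\setminus O_\alpha$. Then (2) holds. Property (1) follows from \eqref{var}, since Yang-Mills connections are smooth in a suitable gauge. \hfill$\Box$

\subsection{Coincidences between abelian energies}

\begin{lemma}\label{Lcoin}
Let $(L,D)$ be admissible on a non-empty connected open set $U\subset\MM$. Let $n\ge1$ and $\theta\in\Theta$, and suppose that $e_\theta-n^2e$ is constant on $U$. Then the constant is $0$. If moreover $\int_M\theta\wedge\theta=n^2\int_M\omega\wedge\omega$, then $\ell$ is trivial and $[\theta]=\pm2\pi n\,c_1(L)$.
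\end{lemma}

\textit{Proof.} By \eqref{var}, $\theta^+\otimes\theta^-=n^2\omega^+\otimes\omega^-$ for every $g\in U$. On $D$ the forms $\omega^\pm$ do not vanish, so there $\theta^+=tn\omega^+$ and $\theta^-=t^{-1}n\omega^-$ for a function $t$. The forms $\theta^+$ and $\omega^+$ are closed, and $\omega^+$ is non-degenerate on $D$. Hence $t$ is constant on $D$. Unique continuation, on the double cover defined by $\ell$, shows that $\ell$ is trivial and that the two identities hold on all of $M$.

Set $p=\|n\omega^+\|^2$, $q=\|n\omega^-\|^2$, $p'=\|\theta^+\|^2=t^2p$ and $q'=\|\theta^-\|^2=t^{-2}q$. These are functions on $U$. The differences $p-q$ and $p'-q'$ are topological, and $p'+q'-p-q$ is constant by hypothesis. So $p'=p+C_1$ and $q'=q+C_2$ for constants $C_1,C_2$. The identity $p'q'=pq$ becomes
$$C_2p+C_1q+C_1C_2=0 .$$
Now $p-q$ is constant, while $p+q=n^2e$ is not, by \eqref{var}. Therefore $C_1+C_2=0$, which is the first assertion. If $p'-q'=p-q$, then also $C_1=C_2$. So both constants vanish, and $t=\pm1$. \hfill$\Box$

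\subsection{Critical values at infinity}

Let $\SP$ be the set of finite sums of energies of Yang-Mills $SO(3)$-connections on the round $S^4$, including $0$. We use the following known facts over a closed Riemannian $4$-manifold.

\begin{enumerate}[(F1)]
\item The Yang-Mills flow $\partial_tA=-d_A^*F_A$ has a smooth solution for all $t\ge0$, for any smooth initial connection~\cite{Waldron}. The solution is gauge equivariant and depends continuously on the initial connection in $C^\infty$, and $\frac d{dt}\YM=-2\|d_A^*F_A\|^2$. A bound for $|F_A|$ on $[t-1,t]$ gives bounds for all covariant derivatives of $F_A$ on $[t-\frac12,t]$. See \cite[\S6.3]{DK}, \cite{Struwe}, \cite[\S3]{Waldron}.
\item Let $A_i$ be a sequence of Yang-Mills connections of bounded energy on $V$, or let $A_i=A(t_i)$ for a flow line on $V$ and suitable $t_i\to\infty$. Along a subsequence,
$$\lim\YM(A_i)=\YM(A_\infty)+\beta .$$
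Here $\beta\in\SP$, and $A_\infty$ is a Yang-Mills connection on a bundle with the same $w_2$ as $V$. If $\beta=0$, that bundle is $V$, and $A_i\to A_\infty$ in $C^\infty$ modulo gauge. See \cite{Uhl}, \cite{Sedlacek}, \cite{Taubes88}, and for the flow \cite{HS}, \cite[\S3]{Waldron}.
\item The energies of non-flat Yang-Mills connections on $S^4$ have a positive lower bound~\cite{Uhl}.
\end{enumerate}

By (F2) on $S^4$ and (F3), the set $\SP$ is closed, and $0$ is isolated in it. By Proposition \ref{Pbranch}, it is countable.

A \emph{limit configuration} for $(g,V)$ is a pair $(A_\infty,\beta)$, where $\beta\in\SP$ and $A_\infty$ is $g$-Yang-Mills on a bundle with the same $w_2$ as $V$. If $\beta=0$, we require that bundle to be $V$. The energy of the configuration is $\YM_g(A_\infty)+\beta$. We call an interval \emph{clean} for $(g,n)$ if every limit configuration for $(g,V_n)$ with energy in that interval has $\beta=0$ and $[A_\infty]\in K_n(g)$.

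\section{Reduction to a finite dimensional problem}

Fix $L$, $n$ and a base point $x_0\in M$. Let $\BB$ be the space of gauge classes of pairs $(A,p)$, where $A$ is a smooth connection on $V_n$ and $p$ is an oriented orthonormal frame of $V_n$ at $x_0$. We give it the $C^\infty$ topology. The space $\BB$ does not depend on the metric, and $SO(3)$ acts on it by changing the frame. Set $\BB_g^s:=\{\YM_g<s\}$. Homology is singular homology with coefficients in $\Z_2$.

\begin{proposition}\label{Phom}
Let $[a,b]$ be clean for $(g,n)$, with $a<c:=n^2e(g)<b$.
\begin{enumerate}[(1)]
\item If $a\le a'<c<b'\le b$, the inclusions $\BB_g^{a}\subset\BB_g^{a'}$ and $\BB_g^{b'}\subset\BB_g^{b}$ induce isomorphisms in homology.
\item $H_*(\BB_g^b,\BB_g^a)\ne0$, and the lowest degree $m(g)$ in which it is non-zero satisfies
$$i_n^-(g)\le m(g)\le i_n^+(g)+b_1+2 .$$
\end{enumerate}
\end{proposition}

We drop the subscript $g$ in this section. Let $\tilde K\subset\BB$ be the preimage of $K_n(g)$. The stabilizer of a connection in $K_n(g)$ is $SO(2)$, so $\tilde K$ is an $S^2$-bundle over $K_n(g)$. It is a compact manifold of dimension $b_1+2$. By cleanness, it contains all the critical points in $\BB$ with energy in $[a,b]$.

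\subsection{Localization by the flow}

\begin{lemma}\label{Lloc}
Part (1) of Proposition \ref{Phom} holds, and
$$H_*(\BB^b,\BB^a)\cong\varprojlim_{\UU}H_*(\UU,\UU\cap\BB^c),$$
where $\UU$ runs over the open neighborhoods of $\tilde K$.
\end{lemma}

\textit{Proof.} By (F1), the flow defines a continuous semiflow $\Psi_t$ on $\BB$. Suppose that $O\subset O'$ are open and forward invariant, and that every trajectory in $O'$ enters $O$. Then each compact subset of $O'$ is carried into $O$ in finite time, so $H_*(O',O)=0$.

By (F2) and cleanness, a trajectory in $\BB^b$ either enters $\BB^a$, or has limiting energy $c$ and accumulates at a point of $\tilde K$. This proves (1), and also $H_*(\BB^c,\BB^a)=0$.

Let $\UU\subset\BB^b$ be an open neighborhood of $\tilde K$ on which $|F_A|$ is bounded. We claim that a trajectory starting close enough to $\tilde K$ stays in $\UU\cup\BB^c$. If not, there are points $z_i$ converging to a point of $\tilde K$ whose trajectories first leave $\UU$ at times $t_i$, with $\YM(\Psi_{t_i}z_i)\ge c$. The points of $\tilde K$ are stationary, so $t_i\to\infty$. The energy lost on $[0,t_i]$ tends to $0$, and the curvature is bounded on that interval.

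By (F1), a subsequence of $\Psi_{t_i}z_i$ converges in $\BB$ to a point of energy $c$ outside $\UU$. On $[t_i-\frac12,t_i]$, the function $\|d_A^*F_A\|^2$ has bounded derivative, and its integral tends to $0$. So the limit is Yang-Mills and lies in $\tilde K\subset\UU$. This contradiction proves the claim.

Let $O_\UU$ be the set of points whose whole forward trajectory lies in $\UU\cup\BB^c$. It is forward invariant, and it contains $\BB^c$ and a neighborhood of $\tilde K$. Thus every trajectory in $\BB^b$ enters the interior of $O_\UU$. By continuity of the flow on finite time intervals, $O_\UU$ is open. Hence $H_*(\BB^b,O_\UU)=0$.

Put $\UU':=O_\UU\cap\UU$, so that $O_\UU=\UU'\cup\BB^c$. By excision, the inclusion induces an isomorphism
$$H_*(\UU',\UU'\cap\BB^c)\cong H_*(\BB^b,\BB^c)\cong H_*(\BB^b,\BB^a).$$
The sets $\UU'$ form a basis of neighborhoods of $\tilde K$, and the lemma follows. \hfill$\Box$

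\subsection{The auxiliary equation}

By the slice theorem~\cite[\S4.2]{DK}, the map $\eta\mapsto[A+\eta,p]$ identifies a neighborhood of the zero section of an $SO(3)$-equivariant vector bundle $\NN\to\tilde K$ with a neighborhood of $\tilde K$ in $\BB$. The fiber of $\NN$ over $[A,p]$ consists of the forms $\eta=\eta^0+\eta^1$ with $d_A^*\eta=0$ and $\eta^0$ orthogonal to the harmonic $1$-forms. The Hessian on this fiber is given by \eqref{hess}.

\begin{lemma}\label{Lred}
There is a finite dimensional $SO(3)$-invariant submanifold $Y\supset\tilde K$ of $\BB$ such that $f:=\YM|_Y$ has the following properties.
\begin{enumerate}[(1)]
\item The critical set of $f$ is $\tilde K$. At $[A,p]\in\tilde K$, the index of $f$ is the number of negative eigenvalues of $H_A$, and its nullity is $\dim_\R\ker H_A+b_1+2$.
\item The inverse limit in Lemma \ref{Lloc} is unchanged if $\BB$ is replaced by $Y$.
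\item If $\iota\in SO(3)$ is a rotation by $\pi$, its fixed set in $Y$ is non-empty and contained in $\tilde K$.
\end{enumerate}
\end{lemma}

\textit{Proof.} Frame $L'$ at $x_0$. The spaces of coclosed $L'$-valued $1$-forms then form a complex vector bundle over $K_n(g)$. At each point, extend the non-positive eigenforms of $H_A$ to smooth sections of this bundle. Then $H_A$ is positive on the $L^2$-orthogonal complement of these sections at all nearby points. By compactness, finitely many sections suffice for all of $K_n(g)$. The fibers have infinite dimension, so a small perturbation makes these sections pointwise independent.

Their complex span is invariant under the stabilizer $SO(2)$. It therefore defines an invariant subbundle $\NN'\subset\NN$ of finite rank, consisting of $L'$-valued forms. The Hessian is $L^2_1$-coercive on its $L^2$-orthogonal complement $\NN''$.

For $\eta'\in\NN'$ we consider the auxiliary equation
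\begin{equation}\label{aux}
d\YM(A+\eta'+\eta'')\big|_{\NN''}=0,\qquad\eta''\in\NN'' .
\end{equation}
By the implicit function theorem in $L^2_4$, it has a unique small solution $\eta''=\psi(\eta')$ for small $\eta'$. This solution is equivariant, $\psi(0)=0$, and by elliptic regularity $\psi$ is continuous with values in $C^\infty$. Let $Y$ be the graph of $\psi$ over a small disc bundle in $\NN'$.

At a critical point of $f$, the differential $d\YM$ vanishes on both $TY$ and $\NN''$. The point is therefore Yang-Mills, and lies in $\tilde K$ by cleanness. Along $\tilde K$, the spaces $TY$ and $\NN''$ are orthogonal for the Hessian, which is positive on $\NN''$. This proves (1).

The Hessian at $A+\eta$ differs from that at $A$ by a form of size at most $C\|\eta\|_{L^2_4}$ with respect to the $L^2_1$-norm. So $\YM$ is convex in $\eta''$ near $\tilde K$, with its minimum at $\psi(\eta')$. The tubes
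$$\{\,|\eta'|<r,\ \ \|\eta''-\psi(\eta')\|_{L^2_k}<r\,\},\qquad k\ge4,\quad r\text{ small},$$
form a basis of neighborhoods of $\tilde K$. The linear homotopy from $\eta''$ to $\psi(\eta')$ retracts each tube onto its intersection with $Y$, and does not increase $\YM$. This proves (2).

Finally, $\iota$ fixes $[A,p]\in\tilde K$ exactly when $p$ maps the axis of $\iota$ to the parallel summand $\R$. At such a point $\iota$ acts on $L'$, hence on the fiber of $\NN'$, as $-1$. This proves (3). \hfill$\Box$

\medskip
\textit{Proof of Proposition \ref{Phom}.} Only (2) remains. The set $\tilde K$ is a compact isolated critical set of $f$, at the level $c$. Let $(Q,Q^-)$ be a Gromoll-Meyer pair for it~\cite{GM,Chang}, constructed from the gradient flow of an invariant metric on $Y$. Thus $Q$ is a compact $\iota$-invariant neighborhood of $\tilde K$, and its exit set $Q^-$ lies in $\{f<c\}$. The homology $H_*(Q,Q^-)$ is the local homology of $f$ at $\tilde K$, that is, the inverse limit in Lemma \ref{Lred}(2). By Lemma \ref{Lloc}, it equals $H_*(\BB^b,\BB^a)$.

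Perturb $f$ near $\tilde K$ to a $C^2$-close Morse function. Its critical points in $Q$ are close to $\tilde K$. By Lemma \ref{Lred}(1), their indices lie between $i_n^-(g)$ and $i_n^+(g)+b_1+2$. So $H_*(Q,Q^-)$ vanishes outside this range.

The Smith inequality~\cite[Ch.~III]{Bredon} states that the total $\Z_2$-Betti number of a compact finite dimensional pair with an involution is at least that of its fixed pair. By Lemma \ref{Lred}(3), the fixed pair of $(Q,Q^-)$ is $(\tilde K^\iota,\emptyset)$, with $\tilde K^\iota\ne\emptyset$. Hence $H_*(Q,Q^-)\ne0$. \hfill$\Box$

\section{Proofs of the main theorems}

\subsection{Proof of Theorem \ref{T1}}

Suppose that the set of metrics for which $\mathcal E(g,w)$ is finite is not meager.

\medskip
\noindent\textbf{(1) Reduction to finitely many functions.} For a finite set $I$ of indices, let
$$\mathcal F_I:=\Bigl\{g\in\bigcap_{\alpha\in I}O_\alpha:\ \mathcal E(g,w)\subset\{f_\alpha(g):\alpha\in I\}\Bigr\}.$$
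By Proposition \ref{Pbranch}, these countably many sets cover the metrics in $\mathcal R$ for which $\mathcal E(g,w)$ is finite. So some $\mathcal F_I$ is dense in a non-empty open set $U\subset\bigcap_{\alpha\in I}O_\alpha$. We fix this $I$, and call the metrics in $\mathcal F_I$ \emph{good}.

By Proposition \ref{Padm}, after shrinking $U$ we may assume that a pair $(L,D)$ with $c_1(L)\equiv w$ is admissible on $U$. For odd $n$ we then have $w_2(V_n)=w$. By \eqref{var}, $de\ne0$ on $U$. Shrinking $U$ again, we find a direction $h$ for which $|de(h)|$ is bounded below and the $|df_\alpha(h)|$, $\alpha\in I$, are bounded above. So there is $n_0$ such that, for $n\ge n_0$, the functions $n^2e$ and $n^2e-f_\alpha$ have no critical points in $U$.

\medskip
\noindent\textbf{(2) Choice of the path.} The sets $\SP$ and $\Theta$ are countable. Therefore all $g_0$ in a residual subset of $U$ satisfy, for every $n\ge n_0$:
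\begin{enumerate}[(a)]
\item $n^2e(g_0)\notin4\pi^2\Z+\SP$, and $n^2e(g_0)\notin f_\alpha(g_0)+\SP$ for $\alpha\in I$;
\item if $\theta\in\Theta$, $\beta\in\SP$ and $n^2e=e_\theta+\beta$ at $g_0$, then this equality holds in a neighborhood of $g_0$.
\end{enumerate}
Indeed, (a) excludes countably many level sets of submersions, and (b) excludes the boundaries of countably many closed sets.

Let $\Phi$ consist of the periods and the $f_\alpha$, $\alpha\in I$. Choose $g_0$ satisfying (a), (b) and the conclusion of Proposition \ref{Ppath}, and let $\gamma$ be the resulting path. The functions $e$, $e_\theta$ and $f_\alpha$, $\alpha\in I$, are all constant along $\gamma$. The path does not depend on $n$.

\medskip
\noindent\textbf{(3) A clean interval along the path.} Fix an odd $n\ge n_0$, and set $c:=n^2e(g_0)$. Let $\Theta_0$ be the set of $\theta$ with $e_\theta=n^2e$ near $g_0$. Let $\mathcal C$ be the union of the sets
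$$4\pi^2\Z_{\ge0}+\SP,\qquad f_\alpha(g_0)+\SP\quad(\alpha\in I),$$
$$e_\theta(g_0)+\SP\quad(\theta\notin\Theta_0),\qquad e_\theta(g_0)+(\SP\setminus\{0\})\quad(\theta\in\Theta_0).$$
This is a locally finite union of closed sets, so $\mathcal C$ is closed. By (a), (b) and Lemma \ref{Lcoin}, $c\notin\mathcal C$. Choose $0<\epsilon<1/4$ with $\mathrm{dist}(c,\mathcal C)>4\epsilon$.

In a small neighborhood of the path, only finitely many $e_\theta$ take a value below $c+1$. So the path has a neighborhood $U'\subset U$ on which these $e_\theta$, the $f_\alpha$ with $\alpha\in I$, and $n^2e$ differ from their values at $g_0$ by less than $\epsilon/4$.

We claim that $[c-3\epsilon,c+3\epsilon]$ is clean for $(g,n)$ whenever $g\in U'$ is good. Let $(A_\infty,\beta)$ be a limit configuration with energy in this interval. There are three cases.
\begin{itemize}
\item $A_\infty$ is an instanton, possibly flat, and its energy lies in $4\pi^2\Z_{\ge0}$.
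\item $A_\infty$ is irreducible and not an instanton. Since $g$ is good, its energy is $f_\alpha(g)$ for some $\alpha\in I$.
\item $A_\infty$ has holonomy algebra $\mathfrak{so}(2)$, and its energy is $e_\theta(g)$ for the class $\theta$ of its curvature.
\end{itemize}
By the choice of $\epsilon$, only the third case can occur, and only with $\theta\in\Theta_0$ and $\beta=0$. Then $A_\infty$ lives on $V_n$, so $\int\theta\wedge\theta=4\pi^2p_1(V_n)=n^2\int\omega\wedge\omega$. By Lemma \ref{Lcoin}, $[A_\infty]\in K_n(g)$. This proves the claim.

\medskip
\noindent\textbf{(4) Invariance of the homology.} Set $\delta:=\epsilon/4$ and
$$P_g(s):=\bigl(\BB_g^{c+\epsilon+s},\ \BB_g^{c-\epsilon+s}\bigr).$$
The ratio of the energies of a connection for two metrics tends to $1$, uniformly in the connection, as their $C^0$-distance tends to $0$. So there is $\delta'>0$ such that, if $g,g'\in U'$ are within $C^0$-distance $\delta'$,
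$$P_g(0)\subset P_{g'}(\delta)\subset P_g(2\delta)\subset P_{g'}(3\delta).$$
Suppose that $g$ and $g'$ are good. Both $n^2e(g)$ and $n^2e(g')$ lie in $(c-\delta,c+\delta)$, hence strictly between the two levels of each of these pairs. By step (3) and Proposition \ref{Phom}(1), both composites of two consecutive inclusions induce isomorphisms in homology. Therefore all three inclusions do, and $m(g)=m(g')$.

The good metrics are dense in $U'$. We may thus choose a finite chain of good metrics along $\gamma$, with consecutive members within distance $\delta'$. Its first member $g'$ and its last member $g''$ can be taken as close as we like to $\gamma(0)$ and $\gamma(1)$. By Proposition \ref{Phom}(2) and the semicontinuity of $i_n^\pm$,
$$i_n^-(\gamma(1))\le i_n^-(g'')\le m(g'')=m(g')\le i_n^+(g')+b_1+2\le i_n^+(\gamma(0))+b_1+2 .$$
The same holds with the two endpoints exchanged.

\medskip
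\noindent\textbf{(5) Conclusion.} These inequalities hold for every odd $n\ge n_0$. Divide by $n^2$ and let $n\to\infty$. Proposition \ref{Pweyl} gives $W(\gamma(0))=W(\gamma(1))$, which contradicts Proposition \ref{Ppath}(3). \hfill$\Box$

\subsection{Proof of Theorem \ref{T2}}

Apply Theorem \ref{T1} with $w=0$. A bundle with $w_2=0$ is the adjoint bundle of an $SU(2)$-bundle. Each of our connections lifts to it, as a Yang-Mills connection with holonomy $SU(2)$.

On an $SU(2)$-bundle the infimum of the energy is the topological bound $4\pi^2|p_1|$. One sees this by grafting concentrated instantons onto the product connection, as in~\cite{Taubes82}. Only instantons attain this bound. Hence our connections are non-minimal, which proves (1).

For (2), let $g\in\mathcal R$ have $\mathcal E(g,0)$ infinite; such metrics are dense. Choose $N$ irreducible solutions with distinct energies, none of them an instanton. Not being an instanton is a $C^1$-open condition on a connection. So is irreducibility, by the Ambrose-Singer theorem. By Proposition \ref{Pbranch}(2), we can replace our solutions by members of $N$ families $A_\alpha$ which have the same energies and both properties at $g$. These properties, and the distinctness of the energies, persist on a neighborhood of $g$. The union of these neighborhoods is open and dense. \hfill$\Box$

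\end{document}
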